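\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}

\title{When flops connect crepant models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A small crepant birational map of $\mathbf{Q}$-factorial klt pairs is a
composite of flops of algebraic spaces if the log canonical divisor is nef
or anti-nef on each component of the indeterminacy locus. This condition is
automatic up to dimension four. In every higher dimension we construct
non-isomorphic $K$-equivalent smooth projective varieties which have no
flop at all, even in the analytic category.
\end{abstract}

We work over $\mathbf{C}$. A birational map of pairs is {\em crepant}, or a
{\em $K$-equivalence}, if the two log canonical divisors have the same
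pull-back to a common resolution. A {\em flop} over $S$ is a crepant map
$X_1 \dashrightarrow X_2$ of $\mathbf{Q}$-factorial klt pairs, not an
isomorphism, given by small projective morphisms $X_1 \to Y \leftarrow X_2$
of relative Picard number one. Here $X_1$, $X_2$ and $Y$ are normal
{\em algebraic spaces} proper over $S$.

Kawamata \cite{flop} proved that a birational map between minimal models is
a composite of flops. Our first result asks for positivity only where the
map is undefined, and there it allows either sign.

\begin{Thm}\label{main}
Let $(X,B)$ and $(X',B')$ be $\mathbf{Q}$-factorial klt pairs with rational
boundaries, projective over a quasi-projective variety $S$. Let
$\alpha: X \dashrightarrow X'$ be a crepant birational map over $S$ which
is an isomorphism in codimension $1$. Assume that, on each irreducible
component of the indeterminacy locus of $\alpha$, either $K_X+B$ or
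$-(K_X+B)$ is nef over $S$. Then $\alpha$ is a composite of flops over $S$.
\end{Thm}

The sign may vary with the component. The proof gives an effective divisor
$H$ and a number $\epsilon>0$ such that $(X,B+\epsilon H)$ is klt and all
the flops are flips for the strict transforms of this pair. If $K_X+B$ or
its negative is nef on the whole of $X$, then all the spaces which occur
are projective over $S$, so the theorem of \cite{flop} is a special case.
We do not assert projectivity in general. For terminal pairs, a crepant map
is always an isomorphism in codimension $1$.

\begin{Cor}\label{four}
The assumption on signs in Theorem~\ref{main} holds whenever the
indeterminacy locus has dimension at most $2$. In particular it can be
omitted if $\dim X \le 4$.
\end{Cor}

It is conjectured in \cite{survey}~Conjecture~3.6 that every
$K$-equivalence of projective $\mathbf{Q}$-factorial terminal pairs is a
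composite of flops. This fails in each dimension not covered by the
corollary:

\begin{Thm}\label{counter}
For every $n \ge 5$ there are non-isomorphic $K$-equivalent smooth
projective varieties $X$ and $X'$ of dimension $n$ with the following
property. If a holomorphic map from $X$ or $X'$ to a complex space
contracts only curves of canonical degree zero, then it contracts no curve.
\end{Thm}

Thus a crepant proper bimeromorphic morphism from $X$ to a normal space is
an isomorphism. The same is true of one from a normal space onto $X$,
because $X$ is smooth. Hence $X$ and $X'$ cannot be connected even if we
allow non-projective flops, flops of higher Picard number, and crepant
divisorial contractions and extractions.

Without nefness, the factorization was proved for threefolds in
\cite{DK}~Theorem~4.6. The paper \cite{toric} treats toric maps, and maps
for which all curves that are negative on the transform of an ample divisor
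have log canonical degree zero. The extensions of \cite{flop} to log
canonical pairs \cite{Hashizume} and to generalized pairs \cite{Chaudhuri}
keep the global nefness. Nefness along the exceptional loci appears in
\cite{Wang}~Corollary~1.10, where it is shown to imply $K$-equivalence. On
the negative side, the fourfolds of \cite{FS} are connected by flops, but
not through smooth projective varieties, and \cite{graph} gives
non-projective toric fivefolds which are not connected to a projective
model by elementary toric flops.

In the proof of Theorem~\ref{main}, the curves to be flopped need not span
an extremal face of the cone of curves. We contract them on the subschemes
defined by multiplier ideals, one jump at a time, and then apply Artin's
criterion; compare the K\"ahler contraction theorems of \cite{HX}.
Termination uses the bound for Cartier indices by local volumes, an idea
taken from \cite{HQZ}. The example follows the principle of Hironaka's
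non-projective threefold: local modifications have to be made in
incompatible orders at different points. Double covers and blow-ups are
also used to obstruct flops in \cite{FS}.

\begin{proof}[Proof of Theorem~\ref{main}]
Throughout this proof, curves are mapped to points of $S$, and the words
nef, ample and semiample are relative to $S$ unless stated otherwise.
Strict transforms of divisors are denoted by the same letters, and $K$
stands for the log canonical divisor of any model of $(X,B)$. Put
$n=\dim X$.

Embed $X'$ in a projective space as a locally closed subvariety. Let $H$ be
a hyperplane section, and $\Lambda_k$ the space of restrictions to $X'$ of
forms of degree $k$, so that $\dim \Lambda_k \ge k^n/n!$. There is a
rational $\epsilon>0$ such that $(X,B+\frac{\epsilon}{k}\Gamma)$ is klt for
all $k \ge 1$ and all $\Gamma \in |\Lambda_k|$. Indeed, on a fixed common
log resolution, the pull-back of $\Gamma$ from $X$ is the sum of $k$ times
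a fixed divisor and the divisor of a form of degree $k$. Its multiplicities
are therefore bounded by a constant times $k$.

Let $A$ be an ample Cartier divisor on $X$, and put $D_t=H+tA$. Fix a
rational $\lambda_*>0$ such that $D_{\lambda_*}$ is ample on $X'$.

Consider a normal algebraic space $V$, proper over $S$ and isomorphic to
$X$ in codimension $1$, on which $K$, $H$ and $A$ are $\mathbf{Q}$-Cartier.
Let $Z$ be the indeterminacy locus of $V \dashrightarrow X'$. For a
rational $\lambda>\lambda_*$, we call $(V,\lambda)$ a {\em stage} if the
following hold:

(a) $V \dashrightarrow X'$ is crepant, and $(V,B+\frac{\epsilon}{k}\Gamma)$
is klt for all $k$ and $\Gamma \in |\Lambda_k|$.

(b) Each irreducible component $T$ of $Z$ has a sign $s=\pm 1$ such that
$sK$ is nef on $T$ and $D_{\lambda}+msK$ is ample on $T$ for $m \gg 0$.

(c) $(D_{\lambda} \cdot C)>0$ for every curve $C$ on $V$ with
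$(K \cdot C)=0$.

By assumption $(X,\lambda)$ is a stage for large $\lambda$. If
$Z=\emptyset$, then $K$ and $D_{\lambda}$ are pulled back from $X'$, so
$V \to X'$ is an isomorphism by (c). We assume $Z \ne \emptyset$ and
construct the next stage. Note that every subvariety of $Z$ is projective
over $S$ by (b).

Take a common log resolution $\mu: W \to V$, $q: W \to X'$ with $W$
projective over $S$, and write
\[
K_W+B_W=\mu^*K, \qquad \mu^*H=q^*H+F.
\]
By the negativity lemma, $F$ is an effective exceptional divisor with
support $\mu^{-1}(Z)$. In particular $(H \cdot C) \ge 0$ for curves $C$ not
contained in $Z$. Since $X'$ is $\mathbf{Q}$-factorial, there is an
effective exceptional $\mathbf{Q}$-divisor $P$ such that $q^*H-P$ is ample
on $W$ in the absolute sense. After perturbing $P$, the ratios
$r(E)=\mathrm{coeff}_E P/\mathrm{coeff}_E F$ are distinct for the
components $E$ of $F$.

Consider the pairs $(c,E)$ such that $c>0$, $E$ is a component of $F$, and
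$\mathrm{coeff}_E(B_W+cF)$ is an integer. List them as $(c_j,E_j)$,
$j \ge 0$, by increasing $c$, and for equal $c$ by decreasing $r(E)$. Put
\[
G_0=-\lfloor B_W \rfloor, \quad G_{j+1}=G_j-E_j, \quad
J_j=\mu_*\mathcal{O}_W(G_j), \quad T_j=\mu(E_j).
\]
The $J_j$ are ideals. They define closed subspaces
$\emptyset=Z_0 \subset Z_1 \subset \cdots$ of $V$ whose support is $Z$ for
large $j$. For a small rational $\delta>0$ depending on $j$, put
$c'_j=c_j-\delta r(E_j)>0$ and
\[
\omega_j=K+c'_jH, \qquad \Delta_j=B_W+c'_jF+\delta P+\Theta_j,
\]
where $\Theta_j \sim_{\mathbf{Q}} c'_jq^*H-\delta P$ is a general effective
ample $\mathbf{Q}$-divisor with small coefficients. Then
$K_W+\Delta_j \sim_{\mathbf{Q}} \mu^*\omega_j$. By the choice of the order,
$\lfloor \Delta_j \rfloor=-G_{j+1}$, and $E_j$ is the only component of $F$
with integral coefficient in $\Delta_j$. The Kawamata--Viehweg vanishing
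theorem gives $R^1\mu_*\mathcal{O}_W(G_{j+1})=0$. Hence
\[
\mathcal{G}_j:=J_j/J_{j+1}=\mu_*\mathcal{O}_{E_j}(G_j)
\]
is a torsion free sheaf on $T_j$, possibly zero. We have
\[
G_j|_{E_j} \sim_{\mathbf{Q}}
K_{E_j}+(\{\Delta_j\}-\Theta_j)|_{E_j}+(\Theta_j-\mu^*\omega_j)|_{E_j}.
\]
So the same theorem on $E_j$ and the Leray spectral sequence give
\begin{equation}\label{vanish}
R^1g_*\mathcal{G}_j=0
\end{equation}
for every proper morphism $g$ from $T_j$ to an algebraic space such that
$-\omega_j$ is $g$-ample.

Call $j$ {\em new} if $Z_j$ and $Z_{j+1}$ have different supports. There
are finitely many new indices. If $j$ is new, then over the generic point
of $T_j$ the function $1$ is a section of $\mathcal{O}_W(G_j)$ but not of
$\mathcal{O}_W(G_{j+1})$. Hence $\mathrm{coeff}_{E_j}G_j=0$ and
$J_{j+1}=J_j \cap I_{T_j}$. So $Z_{j+1}=Z_j \cup T_j$ scheme-theoretically,
and $\mathcal{G}_j$ is the ideal of the subscheme $R_j=T_j \cap Z_j$ of
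$T_j$. No coefficient of $\Delta_j-E_j$ equals $1$. Therefore
$(E_j,(\Delta_j-E_j)|_{E_j}) \to T_j$ makes $[T_j,\omega_j]$ a quasi-log
scheme with non-qlc locus $R_j$. The cone and base point free theorems of
Ambro and Fujino (\cite{Ambro}, \cite{Fujino}~Theorems~6.7.4 and 6.5.1,
\cite{Fujino2}~Theorem~1.6) then say the following.

(C) For an ample $\mathbf{Q}$-divisor $N$ on $T_j$, the cone
$\overline{NE}(T_j/S)$ is the sum of its part where $\omega_j+N \ge 0$, the
image of $\overline{NE}(R_j/S)$, and finitely many rays spanned by curves.

(B) A nef $\mathbf{Q}$-Cartier divisor $L$ on $T_j$ is semiample if it is
semiample on the scheme $R_j$ and $aL-\omega_j$ is ample for some $a>0$.

\begin{Lem}\label{threshold}
There are rational numbers $\tau \in (\lambda_*,\lambda)$ and $m_0>0$ such
that
\begin{equation}\label{abs}
(D_{\tau} \cdot C)+m_0|(K \cdot C)| \ge 0
\end{equation}
for all curves $C \subset Z$, and $(K \cdot C)=(D_{\tau} \cdot C)=0$ for at
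least one of them.
\end{Lem}

\begin{proof}
For each new $j$, let $s$ be the sign of a component of $Z$ containing
$T_j$. Apply (C) to $N=\eta(D_{\lambda}+msK)$, where $m$ is large and
$0<\eta<c'_j\lambda_*/\lambda$. Let $\mathcal{N}_j$ be the first of the
three summands. If $0 \ne z \in \mathcal{N}_j$ and $(K \cdot z)=0$, then
$(D_{\lambda} \cdot z)>0$ and
$c'_j(H \cdot z) \ge -\eta(D_{\lambda} \cdot z)$. Since
\begin{equation}\label{convex}
D_t=\frac{t}{\lambda}D_{\lambda}+\Bigl(1-\frac{t}{\lambda}\Bigr)H,
\end{equation}
we get $(D_t \cdot z)>0$ for all $t \in [\lambda_*,\lambda]$. As $sK$ is
nef, compactness shows that, for each such $t$, the divisor $D_t+m'sK$ is
non-negative on $\mathcal{N}_j$ for $m' \gg 0$.

Let $\mathcal{C}$ be the finite set of curves given by (C) for all new $j$.
Let $\tau$ be the least $t \in [\lambda_*,\lambda]$ such that
$(D_t \cdot C) \ge 0$ for all $C \in \mathcal{C}$ with $(K \cdot C)=0$. It
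is rational, and $\tau<\lambda$ by (c).

We prove (\ref{abs}) for curves in $Z_j$ by induction on $j$, enlarging
$m_0$ at each new index. For a new $j$ and large $m_0$, the divisor
$D_{\tau}+m_0sK$ is non-negative on the first summand of (C) by the above,
on the second by induction, and on the third by the choice of $\tau$. Hence
it is nef on $T_j$, as required.

The divisor $\mu^*D_{\lambda_*}-q^*D_{\lambda_*}$ is, like $F$, effective
and exceptional with support $\mu^{-1}(Z)$. So it is negative on some curve
contracted by $q$. The image $C \subset Z$ of this curve has
$(K \cdot C)=0$ and $(D_{\lambda_*} \cdot C)<0$. Therefore
$\tau>\lambda_*$, and the last assertion follows from the minimality of
$\tau$.
\end{proof}

Call a curve on $V$ {\em null} if $K$ and $D_{\tau}$ have degree zero on
it. By (c) and (\ref{convex}), a null curve is negative on $H$, and so lies
in $Z$. Enlarge $m_0$ so that it also works in (b), and put
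\[
L_s=D_{\tau}+(m_0+1)sK.
\]
Let $T$ be a subvariety of a component of $Z$ with sign $s$. Then $L_s$ is
nef on $T$, and it has degree zero exactly on the null curves. Moreover,
for every $c>0$,
\begin{equation}\label{ample}
aL_s-(K+cH) \text{ is ample on } T \text{ for } a \gg 0.
\end{equation}
Indeed, for small $\eta>0$ we can write
$D_{\tau}-\eta cH=uD_{\tau}+vD_{\lambda}$ with $u,v>0$ and $u+v<1$. Then
$L_s-\eta(K+cH)$ is the sum of $u(D_{\tau}+m_0sK)$, $v(D_{\lambda}+m_0sK)$
and a positive multiple of $sK$. It follows that, if a proper morphism from
$T$ over $S$ contracts only null curves, then $-H$ and all $-\omega_j$ are
relatively ample.

\begin{Lem}\label{contract}
There is a small projective morphism $g: V \to Y$ onto a normal algebraic
space proper over $S$ which contracts exactly the null curves. The divisor
$-H$ is $g$-ample, and $K$ and $D_{\tau}$ are pulled back from $Y$. If $T$
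is a component of $Z$ with sign $s$, then $L_s$ is ample on $g(T)$.
\end{Lem}

\begin{proof}
Let $s_j$ be the sign of a component of $Z$ containing $T_j$. We construct
by induction morphisms $g_j: Z_j \to Y_j$ to algebraic spaces proper over
$S$, which contract exactly the null curves and satisfy
$g_{j*}\mathcal{O}_{Z_j}=\mathcal{O}_{Y_j}$. We show at the same time that
$L_{s_k}$ is semiample on $T_k$ for new $k<j$. Suppose that $g_j$ is given.

The sheaf $\mathcal{O}_{Z_j}$ is filtered with quotients $\mathcal{G}_k$,
$k<j$, so $R^1g_{j*}\mathcal{O}_{Z_j}=0$ by (\ref{vanish}). By the
exponential sequence, a line bundle whose Chern class vanishes on a fiber
of $g_j$ is trivial near that fiber. The fibers are projective, since $-H$
is ample on them, so numerically trivial line bundles on them have torsion
Chern classes. Hence multiples of $K$ and $D_{\tau}$ descend to line
bundles on $Y_j$. For new $k<j$, the Stein factorization of $g_j|_{T_k}$ is
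the morphism defined by $L_{s_k}$. Thus $L_{s_k}$ is ample on $g_j(T_k)$.

Suppose that $j$ is not new. We may assume $\mathcal{G}_j \ne 0$. Then
$T_j \subset Z_j$, and $\mathcal{G}_j$ is an ideal of square zero in
$\mathcal{O}_{Z_{j+1}}$. By (\ref{vanish}), the \'etale sheaf
$g_{j*}\mathcal{O}_{Z_{j+1}}$ is an extension of $\mathcal{O}_{Y_j}$ by the
coherent ideal $g_{j*}\mathcal{G}_j$ of square zero. It defines a
thickening $Y_{j+1}$ of $Y_j$ and the morphism $g_{j+1}$.

Suppose that $j$ is new. Each irreducible component of $R_j$ lies in some
$T_k$ with $k<j$ new. On that component $L_{s_j} \equiv L_{s_k}$, because
$K$ is numerically trivial there if the two signs differ. So $L_{s_j}$ is
ample on the scheme-theoretic image of $R_j$ in $Y_j$, and is semiample on
$R_j$. By (B) and (\ref{ample}) it is semiample on $T_j$. Let
$h: T_j \to \bar T$ be the associated morphism, with
$h_*\mathcal{O}_{T_j}=\mathcal{O}_{\bar T}$. By (\ref{vanish}),
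$h_*\mathcal{O}_{R_j}$ is the structure sheaf of a closed subscheme
$\bar R \subset \bar T$. By the rigidity lemma, $g_j|_{R_j}$ factors
through a finite morphism $\bar R \to Y_j$. The push-out of a closed
immersion and a finite morphism exists as an algebraic space
(\cite{Artin}~Theorem~6.1). We put
\[
Y_{j+1}=Y_j \sqcup_{\bar R} \bar T.
\]
The map $Y_j \sqcup \bar T \to Y_{j+1}$ is finite and surjective. Since
$Z_{j+1}=Z_j \sqcup_{R_j} T_j$, the morphisms $g_j$ and $h$ glue to the
required $g_{j+1}$. This completes the induction.

We now use Artin's criterion (\cite{Artin}~Theorems~3.1, 6.2 and
Corollary~6.10). Let $F'$ be an effective Cartier divisor on an algebraic
space $\tilde V$, and $f: F' \to Y'$ a proper surjection for which
$\mathcal{O}_{F'}(-F')$ is relatively ample. Assume that, for each $k$, the
pull-back of any function on $Y'$ extends to $kF'$, \'etale locally on
$Y'$. Then $f$ extends to a proper morphism $\tilde V \to Y$, where $Y'$ is
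closed in $Y$ and $\tilde V \setminus F' \cong Y \setminus Y'$.

Take for $\tilde V$ the normalized graph of $V \dashrightarrow X'$, and for
$F'$ a Cartier multiple of the difference of the two pull-backs of $H$. For
each $k$, the divisor $kF'$ is mapped into $Z_j$ when $j$ is large. Choose
$j$ beyond all new indices such that $F'$ is mapped into $Z_j$, and let $f$
be the induced morphism onto the scheme-theoretic image $Y' \subset Y_j$.
Since $-H$ is $g_j$-ample and $H$ is ample on $X'$, the divisor $-F'$ is
$f$-ample. Functions on $Y'$ lift locally to every $Y_{j'}$ with
$j' \ge j$, and so extend to every $kF'$.

Thus the criterion applies. By Stein factorization we may take $Y$ normal.
By the rigidity lemma we obtain morphisms $g: V \to Y$ and $Y \to S$. The
morphism $g$ is an isomorphism outside $Z$ and contracts exactly the null
curves, and $-H$ is $g$-ample. The divisors $K$ and $D_{\tau}$ descend by
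the base point free theorem, applied \'etale locally on $Y$. The last
assertion follows because each component of $Z$ is $T_j$ for a new $j$.
\end{proof}

The pair $(V,B+\epsilon H)$ is klt and $-(K+\epsilon H)$ is $g$-ample. By
\cite{BCHM}~Theorem~1.2, applied \'etale locally, the algebra
$\bigoplus_{k \ge 0} \mathcal{O}_Y(kH)$ is finitely generated. Its Proj is
a small projective morphism $g^+: V^+ \to Y$ for which $H$ is relatively
ample. The divisors $K$, $H$ and $D_{\tau}$ are $\mathbf{Q}$-Cartier on
$V^+$, hence so is $A$.

We claim that $(V^+,\tau/(1+\eta))$ is a stage for small rational $\eta>0$.
Condition (a) holds because $V \dashrightarrow V^+$ is crepant for $K$ and
does not decrease discrepancies for $K+\frac{\epsilon}{k}\Gamma$. The new
indeterminacy locus lies over $g(Z)$. If $T$ is a component of $Z$ with
sign $s$, then on $(g^+)^{-1}(g(T))$ the divisor $sK$ is nef and
$L_s+\eta H$ is ample. This gives (b), and also (c) for curves over $g(Z)$.
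Any other curve with $(K \cdot C)=0$ has $(H \cdot C) \ge 0$. It also has
$(D_{\tau} \cdot C)>0$, as we see from its strict transform on $V$ and
(\ref{convex}). This proves the claim.

Repeating the construction, we obtain a strictly decreasing sequence of
numbers $\tau$. The next lemma shows that the process stops.

\begin{Lem}
The numbers $\tau$ belong to a finite set which depends only on $n$,
$\epsilon$ and $\lambda_*$.
\end{Lem}

\begin{proof}
We first bound the Cartier indices as in \cite{HQZ}. Let $x$ be a closed
point of an \'etale chart of $V$, and $v$ a valuation centered at $x$ with
finite log discrepancy $a(v)$ for $(V,B)$. If $kH$ is Cartier, a local
trivialization embeds $\Lambda_k$ in $\mathcal{O}_x$. By (a), $v$ is at
most $ka(v)/\epsilon$ on its non-zero elements. So the ideal
$\{v>ka(v)/\epsilon\}$ has colength at least $k^n/n!$, and
\[
\widehat{\mathrm{vol}}(x,V,B):=\inf_v a(v)^n\mathrm{vol}(v) \ge \epsilon^n.
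\]
By \cite{XZ}~Corollary~1.4, the Cartier index at $x$ of a
$\mathbf{Q}$-Cartier Weil divisor is at most
$n^n/\widehat{\mathrm{vol}}(x,V,B)$. Hence $rH$ and $rA$ are Cartier for a
positive integer $r$ depending only on $n$ and $\epsilon$.

By \cite{length}, applied \'etale locally on $Y$, there is a curve $C$
contracted by $g$ with $0<-((K+\epsilon H) \cdot C) \le 2n$. Since $C$ is
null,
\[
0<-(H \cdot C) \le \frac{2n}{\epsilon}, \qquad
0<(A \cdot C)=\frac{-(H \cdot C)}{\tau} \le \frac{2n}{\epsilon\lambda_*}.
\]
Both numbers lie in $\frac1r\mathbf{Z}$, and $\tau$ is their ratio.
\end{proof}

We have obtained a chain $X=V_0,V_1,\dots,V_l=X'$ with small projective
morphisms $V_i \to Y^{(i)} \leftarrow V_{i+1}$. It remains to divide it
into flops. Suppose that a $\mathbf{Q}$-factorial model $\tilde X$, with a
small projective morphism to $V_i$, has been reached from $X$ by flops. Run
the MMP with scaling for the klt pair $(\tilde X,B+\epsilon H)$ over
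$Y^{(i)}$. Such an MMP for a projective birational morphism exists and
terminates by \cite{BCHM}; for algebraic spaces see \cite{LM}~Theorem~A and
also \cite{VP}. Its steps are small and crepant for $K$, so they are flops.
On the last model $H$ is nef, hence semiample, over $Y^{(i)}$, and defines
a small projective morphism to $V_{i+1}$. In the end we reach a model which
is small and projective over $X'$. It equals $X'$ because $X'$ is
$\mathbf{Q}$-factorial.

Finally suppose that $sK$ is nef on $X$, and hence on every stage. We check
by induction that $D_{\lambda}+msK$ is ample on $V$ for $m \gg 0$. If so,
then for large $m_0$ the divisor $D_{\tau}+m_0sK$ is nef on $V$ by
(\ref{abs}) and (\ref{convex}), and the proof of (\ref{ample}) works with
$V$ in place of $T$. By the base point free theorem $L_s$ is semiample, and
so it is ample on $Y$. Then $L_s+\eta H$ is ample on $V^+$. Thus all the
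spaces are projective over $S$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{four}]
Let $Z$ and $Z'$ be the indeterminacy loci of $\alpha$ and $\alpha^{-1}$,
and let $p$ and $q$ be the projections from the graph to $X$ and $X'$.
Since $\alpha$ is small and both varieties are $\mathbf{Q}$-factorial,
$X \setminus Z \cong X' \setminus Z'$. So $p^{-1}(Z)=q^{-1}(Z')$, and every
point of this set lies on a curve contracted by $q$. The image of such a
curve in $X$ is a curve in $Z$ which is vertical over $S$ and has degree
zero for $K=K_X+B$.

Let $T$ be a component of $Z$. There is nothing to prove unless $T$ is a
surface on which $K$ is not numerically trivial over $S$. In that case
choose an irreducible closed curve $C \subset T$, contained in no other
component of $Z$, which is either horizontal over $S$ or has
$(K \cdot C) \ne 0$. Lift it to the graph. Its image in $X'$ is an
irreducible curve $R$. Through a general point of $C$ there passes a curve
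different from $C$ and contained in $T \cap p(q^{-1}(R))$. Hence
$T \subset p(q^{-1}(R))$. One of $\pm(K_{X'}+B')$ is nef over $S$ on $R$,
and the same sign works on $T$ because $\alpha$ is crepant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
We construct a fivefold with two projective small crepant resolutions. The
exceptional curves will come in three kinds $\sigma$, $\phi$ and $\gamma$.
Contracting a $\phi$ will force the contraction of a $\sigma$, and
contracting a $\sigma$ will force that of a $\gamma$. A blow-up compatible
with the $K$-equivalence will then forbid the contraction of $\gamma$.

We start with a local model. Indices are taken modulo $3$. Fix distinct
$t_1,t_2,t_3 \in \mathbf{C}$. Let $U$ be the variety of
$x_1,x_2,x_3 \in \mathbf{C}^2$ and $u_1,u_2,u_3,t \in \mathbf{C}$ such that
\[
\det(x_{k+1},x_{k+2})=(t-t_k)u_k \qquad (k=1,2,3).
\]
The torus with character group $\mathbf{Z}^3/\mathbf{Z}(e_1+e_2+e_3)$ acts
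on $U$, with weight $e_k$ on $x_k$ and $-e_k$ on $u_k$. Let $Y$ be the
affine quotient, a normal fivefold. Let $M_i \to Y$ and $M'_i \to Y$ be the
GIT quotients for the characters $d_i=e_{i+1}-e_{i-1}$ and $-d_i$. Where
$x_1 \otimes x_2 \otimes x_3 \ne 0$, the variety $Y$ is smooth and these
morphisms are isomorphisms.

For $t \ne t_1,t_2,t_3$ we can eliminate the $u_k$. There $Y$ is the
product of an open subset of the $t$-line with the affine cone over the
Segre variety $(\mathbf{P}^1)^3$. The semistable locus for $d_i$ is
$\{x_i \ne 0,\ x_{i+1} \ne 0\}$. So for fixed $t$ the space $M_i$ is the
total space of $\mathcal{O}(-1,-1)^2$ over
$\mathbf{P}^1_{x_i} \times \mathbf{P}^1_{x_{i+1}}$. On the zero section we
write
\[
\gamma=\mathbf{P}^1_{x_i} \times \{\mathrm{pt}\}, \qquad
\phi=\{\mathrm{pt}\} \times \mathbf{P}^1_{x_{i+1}}.
\]
For $M'_i$ one exchanges $x_{i+1}$ and $x_{i-1}$.

Near $t=t_k$ put $(x,y,z,u,b)=(x_{k+1},x_{k+2},x_k,u_k,t-t_k)$. The only
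remaining equation is $\det(x,y)=bu$, and the invariants are generated by
$b$, $x \otimes y \otimes z$ and $uz$. Thus the singular locus of $Y$
consists of the $t$-line $C$ and three disjoint planes
\[
P_k=\{b=0,\ x \otimes y \otimes z=0\}
\]
with coordinates $uz$, each meeting $C$ at its origin. Where $uz \ne 0$ we
normalize $u=1$. We find that, along $P_k \setminus C$, the variety $Y$ is
the product of $P_k \setminus C$ with the cone $Q=\{x \otimes y\}$ over
$(\mathbf{P}^1)^2$. We use two resolutions near $t=t_k$.

(I) For $M_{k+1}$, the character is the weight of $yu$ and of $xy^2$, and
the semistable locus is $\{y \ne 0,\ (x,u) \ne 0\}$. The inverse image
$\{z=0\}$ of $C$ is a $\mathbf{P}^1$-bundle over $\mathbf{P}^1_y \times C$,
which extends the family of the $\gamma$. Its part over $b=0$ is the
Hirzebruch surface $\mathbf{F}_2$, with negative section $\{x=0\}$. The
locus $\{x=0\}$ is $\mathbf{P}^1_y \times P_k$; we call its fibers over
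$P_k$ the curves $\sigma$. The curve $\phi$ given by $x=(\xi,0)$ has the
equation $\xi y_2=bu$. As $b \to 0$ it degenerates to $\sigma+\gamma$.

(II) For $M_{k+2}$, the character is the weight of $yz^2$, and the
semistable locus is $\{y \ne 0,\ z \ne 0\}$. The exceptional locus
$\{x=0\}$ is the union of
\[
\{u=0\}=\mathbf{P}^1_y \times \mathbf{P}^1_z \times C
\quad \text{and} \quad
\{b=0\}=\mathbf{P}^1_y \times \mathrm{Bl}_0P_k.
\]
So the family of the $\sigma$ extends over $\mathrm{Bl}_0P_k$, and its
members over the exceptional curve are curves $\gamma$.

In both cases the semistable locus is smooth and the torus acts freely on
it. Hence the quotients are small resolutions. They coincide where
$uz \ne 0$. Since $d_{k+2}-d_{k+1}=3e_k$, multiplication by $z_1^3$
identifies their GIT polarizations where $uz_1 \ne 0$. The resolutions
$M'_{k+1}$ and $M'_{k+2}$ are described by (II) and (I) respectively, with
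$x$ and $y$ exchanged.

Next we join these models in a cycle. Let $l_k=\{uz_2=0\} \subset P_k$, and
let $N$ be the nodal curve $C \cup l_1 \cup l_2 \cup l_3$. Take three
disjoint curves $C_i^{\circ} \cong C \setminus \{t_i\}$, and three curves
$l_k^{\circ} \cong \mathbf{C}^*$ mapping to $l_k$ by $w \mapsto w^2-1$.
Glue the points $1$ and $-1$ of $l_k^{\circ}$ to the points $t_k$ of
$C_{k+1}^{\circ}$ and $C_{k+2}^{\circ}$ respectively. The result is a
connected affine curve $N^{\circ}$, a hexagon with six nodes, and it is
\'etale over $N$.

An \'etale algebra over a quotient ring lifts to an \'etale algebra
(\cite{Stacks}~Tag~04D1). So there is an affine \'etale $Y^{\circ} \to Y$
with $Y^{\circ} \times_Y N=N^{\circ}$. Shrinking it around $N^{\circ}$, we
may assume that $Y^{\circ}$ and the inverse images $P_k^{\circ}$ of the
$P_k$ are irreducible. The open sets
\[
Y_i^{\circ}=Y^{\circ} \setminus
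(C_{i+1}^{\circ} \cup C_{i+2}^{\circ} \cup P_i^{\circ})
\]
cover $Y^{\circ}$. The singular points of
$Y_{k+1}^{\circ} \cap Y_{k+2}^{\circ}$ lie over $P_k \setminus C$. Hence
the $M_i \times_Y Y_i^{\circ}$ glue to a proper small resolution
$M \to Y^{\circ}$. In the same way the $M'_i$ give $M' \to Y^{\circ}$. For
either resolution, {\em each $C_i^{\circ}$ and each $P_k^{\circ}$ contains
one node of type} (I) {\em and one of type} (II).

\begin{Lem}\label{polarize}
After replacing $Y^{\circ}$ by an \'etale neighborhood of $N^{\circ}$,
there are line bundles on $M$ and $M'$ which are ample on the fibers over
$N^{\circ}$.
\end{Lem}

\begin{proof}
The formal completion of $M$ along the inverse image of $N^{\circ}$ is
covered by its three parts over the $Y_i^{\circ}$, and they have no common
point. The double intersections lie over the $l_k^{\circ}$ with the nodes
removed, where $uz_1 \ne 0$. So the three GIT polarizations glue to a
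formal line bundle.

Let $\mathcal{A}$ be the coordinate ring of $Y^{\circ}$, and
$\hat{\mathcal{A}}$ its completion along $N^{\circ}$. By Grothendieck's
existence theorem the bundle is algebraic over $\hat{\mathcal{A}}$. By
Popescu's theorem (\cite{Stacks}~Tag~07GC), $\hat{\mathcal{A}}$ is a
filtered colimit of smooth $\mathcal{A}$-algebras. So the bundle is defined
over a smooth affine $Y^{\circ}$-scheme with a section over $N^{\circ}$.
This section extends to an \'etale neighborhood of $N^{\circ}$
(\cite{Stacks}~Tag~07M7), and we pull the bundle back along the extension.
We then do the same for $M'$.
\end{proof}

We shrink $Y^{\circ}$ once more, so that it and the $P_k^{\circ}$ are
irreducible. The following compactification uses a form of N\'eron's
blow-up.

\begin{Lem}\label{compact}
There is a normal projective variety $\bar Y$, containing $Y^{\circ}$ as an
open subset, whose singular locus is the union of the closures $\bar C_i$
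and $\bar P_k$ of the $C_i^{\circ}$ and $P_k^{\circ}$. These closures are
smooth and meet only at the six nodes. Away from the nodes, the blow-up of
any one of them, say $\Sigma$, is smooth along its exceptional divisor.
This divisor is $\Sigma \times (\mathbf{P}^1)^r$, with normal bundle
$\mathcal{O}(-1,\dots,-1)$ on the fibers, where $r=3$ for $\bar C_i$ and
$r=2$ for $\bar P_k$.
\end{Lem}

\begin{proof}
Start with any projective compactification. By blowing up in the boundary,
we first make the boundary the support of a Cartier divisor, then separate
the six closures along the boundary, and then make them smooth.

Let $\Sigma$ be one of the closures and $I$ its ideal. We work on finitely
many affine charts $\mathrm{Spec}\,\mathcal{A}$ which cover the boundary,
avoid the nodes, and on which the boundary divisor has an equation $w$.
Away from the boundary and the nodes, our local description gives an
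isomorphism
\[
\textstyle\bigoplus_k I^k/I^{k+1} \cong
\mathcal{O}_{\Sigma} \otimes \mathcal{R},
\]
where $\mathcal{R}$ is the homogeneous coordinate ring of the Segre variety
$(\mathbf{P}^1)^r$. Let $\bar v_1,\dots,\bar v_{2^r}$ be a basis of
$\mathcal{R}_1$. The relations of $\mathcal{R}$ are generated by finitely
many quadrics $\rho$.

Fix $a$ such that, on every chart, $w^a\bar v_l$ is the class of an element
$v_l \in I$. Let $J \subset I$ be the inverse image of
$\sum_l \mathcal{O}_{\Sigma}w^a\bar v_l \subset (I/I^2)[w^{-1}]$, and $J_0$
the inverse image of zero. These ideals are independent of the charts, and
$J=(v_1,\dots,v_{2^r})+J_0$. For large $e$ we have
\[
w^eI \subset J, \qquad w^eJ_0 \subset I^2, \qquad w^e\rho(v) \in I^3.
\]
Blow up the ideal $(J,w^{4e})$, whose zero set is the boundary of $\Sigma$.
The strict transform of $\Sigma$ is isomorphic to $\Sigma$. It lies in the
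charts $\mathcal{A}'=\mathcal{A}[J/w^{4e}]$, where its ideal is
$I'=(J/w^{4e})\mathcal{A}'$. We have $I \subset w^{3e}I'$, hence
\[
J_0/w^{4e} \subset I'^2, \qquad \rho(v/w^{4e}) \in I'^3.
\]
So the elements $v_l/w^{4e}$ define a surjection
$\mathcal{O}_{\Sigma} \otimes \mathcal{R} \to \bigoplus_k I'^k/I'^{k+1}$.
It is injective, because it is so generically and its source is torsion
free. On different charts these isomorphisms differ by scalars in degree
one.

This gives the description of the exceptional divisor over $\Sigma$. As
that divisor is smooth and Cartier, the blow-up is smooth along it. We
treat the six closures in this way. The remaining singular points then form
a closed subset of the boundary disjoint from the closures, and we resolve
them.
\end{proof}

Away from the nodes, $M$ is obtained from the blow-up of the singular locus
of $Y^{\circ}$ by contracting one factor $\mathbf{P}^1$ in each exceptional
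divisor. A divisor which is a $\mathbf{P}^1$-bundle with normal degree $-1$
on the fibers can be contracted to give a complex manifold \cite{FN}. So
Lemma~\ref{compact} extends $M$ to a small resolution $\bar M \to \bar Y$.
Away from the nodes, it has a $\mathbf{P}^1$-bundle over $\bar P_k$ and a
$\mathbf{P}^1 \times \mathbf{P}^1$-bundle over $\bar C_i$.

The line bundle of Lemma~\ref{polarize} extends to $\bar M$, by taking the
closure of an algebraic divisor which represents it. Its degrees on the
curves $\sigma$, $\gamma$ and $\phi$ are constant in families, so it is
ample on all fibers. Therefore $\bar M$ is projective. These curves have
canonical degree zero and span the classes of all contracted curves. By the
base point free theorem, $K_{\bar Y}$ is $\mathbf{Q}$-Cartier and $\bar M$
is crepant over $\bar Y$. We construct $\bar M'$ in the same way.

Take the double cover of $\bar Y$ branched along a general divisor in a
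large even multiple of an ample class. It is \'etale over the nodes, and
the inverse images of the $\bar C_i$ and $\bar P_k$ are irreducible. Let
$\hat Y$ be its product with a smooth projective variety of dimension $n-5$
with ample canonical divisor. Then $K_{\hat Y}$ is ample, and the base
changes $\hat M$ and $\hat M'$ are smooth projective crepant resolutions of
$\hat Y$.

For each $i$ choose a point of $\hat Y$ over a general point of
$C_i^{\circ}$. In the fibers over it take the curves
$\phi_i \subset \hat M$ and $\phi'_i \subset \hat M'$ given by $x_i=(1:0)$.
Near these fibers both varieties map to $\mathbf{P}^1_{x_i}$. Over the
affine line around $(1:0)$, they are the two small resolutions of the
product of $Q$ with a manifold of dimension $n-3$. The curves $\phi_i$ and
$\phi'_i$ are the scheme-theoretic fibers over the same point of this
product. So their ideals have the same pull-back to a common resolution.

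Blow up the three curves on each side, with exceptional divisors $E_i$ and
$E'_i$. This adds $(n-2)\sum E_i$ and $(n-2)\sum E'_i$ to the canonical
divisors, so the induced birational map $\alpha$ is still a
$K$-equivalence. It is not an isomorphism. Finally blow up a general point
$p$ and the point $\alpha(p)$, and call the resulting varieties $X$ and
$X'$.

They are not isomorphic. Indeed, they are of general type, so the group of
birational automorphisms is finite. An isomorphism would be
$\alpha \circ \beta$ for some $\beta$ in this group. Since $p$ is general,
$\beta$ is a local isomorphism at $p$, and $\alpha$ is one at $\beta(p)$.
The exceptional divisor over $p$ must be sent to a divisor on $X'$, so
$\beta(p)=p$. Hence $\beta=1$, a contradiction.

Now let $g$ be a holomorphic map from $X$ which contracts only curves of
canonical degree zero. By the rigidity lemma, if $g$ contracts one member
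of a connected flat family of connected curves, then it contracts every
member.

First, $g$ contracts no $\gamma$. Otherwise it contracts all the $\gamma$
over some $\bar C_i$ outside the fiber containing $\phi_i$. By continuity
it contracts the strict transform of a $\gamma$ which meets $\phi_i$. But
this curve has canonical degree $n-2$.

Secondly, $g$ contracts no $\sigma$. Indeed, each $\bar P_k$ contains a
node of type (II), so the connected family of the $\sigma$ over it contains
curves $\gamma$. This family also contains the negative sections of the
fibers $\mathbf{F}_2$.

Thirdly, $g$ contracts no $\phi$. Indeed, each $\bar C_i$ contains a node
of type (I), where $\phi$ degenerates to $\sigma+\gamma$.

Suppose that $g$ contracts an irreducible curve $\Gamma$. The divisor $K_X$
is the sum of the pull-back of the ample divisor $K_{\hat Y}$ and an
effective divisor lying over finitely many points. So $\Gamma$ lies in a
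fiber over $\hat Y$. A non-trivial fiber which has not been modified by the
blow-ups is a curve $\sigma$, a surface $\mathbf{P}^1 \times \mathbf{P}^1$,
or a surface $\mathbf{F}_2$. On these surfaces $\Gamma$ is linearly
equivalent to a non-negative combination of $\gamma$ and $\phi$, or of
$\gamma$ and $\sigma$. Then $g$ contracts one of these curves, which is
impossible.

On the exceptional divisor over $p$ all curves have negative canonical
degree. On the strict transform of the fiber
$\mathbf{P}^1 \times \mathbf{P}^1$ containing $\phi_i$, the only curves of
canonical degree zero are the $\phi$. The conormal bundle of $\phi_i$ is
$\mathcal{O}^{n-3} \oplus \mathcal{O}(1)^2$, and $K_X|_{E_i}$ is a negative
multiple of the tautological class. So the only curves of canonical degree
zero on $E_i$ are the $\phi_i \times \{\mathrm{pt}\}$ in
$\mathbf{P}(\mathcal{O}^{n-3})=\phi_i \times \mathbf{P}^{n-4}$. They belong
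to the family of the $\phi$, whose parameter space has been blown up at the
point corresponding to $\phi_i$. Thus no such $\Gamma$ exists.

The argument for $X'$ is the same, with the types (I) and (II) of the nodes
exchanged.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ambro}
Ambro, Florin.
{\em Quasi-log varieties}.
Proc. Steklov Inst. Math. {\bf 240} (2003), 214--233.

\bibitem{Artin}
Artin, Michael.
{\em Algebraization of formal moduli. II. Existence of modifications}.
Ann. of Math. {\bf 91} (1970), 88--135.

\bibitem{BCHM}
Birkar, Caucher; Cascini, Paolo; Hacon, Christopher D.; McKernan, James.
{\em Existence of minimal models for varieties of log general type}.
J. Amer. Math. Soc. {\bf 23} (2010), 405--468.

\bibitem{Chaudhuri}
Chaudhuri, Priyankur.
{\em Flops and minimal models for generalized pairs}.
Preprint, 2023.

\bibitem{FN}
Fujiki, Akira; Nakano, Shigeo.
{\em Supplement to ``On the inverse of monoidal transformation''}.
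Publ. Res. Inst. Math. Sci. {\bf 7} (1971/72), 637--644.

\bibitem{Fujino}
Fujino, Osamu.
{\em Foundations of the minimal model program}.
MSJ Memoirs {\bf 35}, 2017.

\bibitem{Fujino2}
Fujino, Osamu.
{\em Cone theorem and Mori hyperbolicity}.
arXiv:2102.11986.

\bibitem{FS}
Fujino, Osamu; Sato, Hiroshi.
{\em Smooth minimal fourfolds not connected by smooth elementary flops}.
arXiv:2611.24292.

\bibitem{HX}
Hacon, Christopher; Xie, Lingyao.
{\em On the K\"ahler MMP and the transcendental base-point-free theorem}.
arXiv:2607.24986.

\bibitem{HQZ}
Han, Jingjun; Qi, Lu; Zhuang, Ziquan.
{\em Boundedness in general type MMP}.
arXiv:2506.20183.

\bibitem{Hashizume}
Hashizume, Kenta.
{\em Relations between two log minimal models of log canonical pairs}.
Internat. J. Math. {\bf 31} (2020).

\bibitem{length}
Kawamata, Yujiro.
{\em On the length of an extremal rational curve}.
Invent. Math. {\bf 105} (1991), 609--611.

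\bibitem{DK}
Kawamata, Yujiro.
{\em $D$-equivalence and $K$-equivalence}.
J. Differential Geom. {\bf 61} (2002), 147--171.

\bibitem{flop}
Kawamata, Yujiro.
{\em Flops connect minimal models}.
Publ. Res. Inst. Math. Sci. {\bf 44} (2008), 419--423.

\bibitem{toric}
Kawamata, Yujiro.
{\em Derived categories of toric varieties III}.
arXiv:1412.8040.

\bibitem{survey}
Kawamata, Yujiro.
{\em Birational geometry and derived categories}.
arXiv:1710.07370.

\bibitem{LM}
Lyu, Shiji; Murayama, Takumi.
{\em The relative minimal model program for excellent algebraic spaces and
analytic spaces in equal characteristic zero}.
arXiv:2209.08732.

\bibitem{Stacks}
The Stacks project authors.
{\em The Stacks project}.

\bibitem{VP}
Villalobos-Paz, David.
{\em Moishezon spaces and projectivity criteria}.
arXiv:2105.14630.

\bibitem{Wang}
Wang, Chin-Lung.
{\em On the topology of birational minimal models}.
J. Differential Geom. {\bf 50} (1998), 129--146.

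\bibitem{XZ}
Xu, Chenyang; Zhuang, Ziquan.
{\em Uniqueness of the minimizer of the normalized volume function}.
Camb. J. Math. {\bf 9} (2021), 149--176.

\bibitem{graph}
{\em A disconnected flip graph for $31$ points in $\mathbf{R}^4$ via toric
fivefolds}.
arXiv:2612.36749.

\end{thebibliography}
\end{document}
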